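\documentclass[a4paper]{amsart}

\usepackage{amssymb}
\usepackage[totalwidth=17cm,totalheight=24cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{question}[theorem]{Question}

\newcommand{\C}{{\mathbb C}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\HH}{{\mathbb H}}
\newcommand{\cB}{{\mathcal B}}
\newcommand{\im}{\operatorname{Im}}

\begin{document}

\title{An isometric embedding of the hyperbolic plane in $\R^4$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct a real-analytic isometric embedding of the complete hyperbolic plane in Euclidean
$4$-space. By the theorems of Hilbert and Efimov, the dimension cannot be lowered. The embedding
uses a rotation of $1$-forms which resembles the landslide of Bonsante, Mondello and Schlenker,
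but in which the angle
varies from point to point. We apply it in orthogonal coordinates whose lines stay at bounded
distance from their neighbors. We also obtain a proper isometric embedding of $\HH^2$ in $\R^5$,
and an isometric embedding of $\HH^n$ in $\R^{4n-4}$.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Throughout, $(\HH^2,g)$ is the complete, simply connected surface of curvature $-1$, and $\R^4$
is identified with $\C^2$. An embedding is an immersion which is a homeomorphism onto its image.

\subsection{The hyperbolic plane in Euclidean spaces}

The problem of finding the smallest Euclidean space that contains a smooth isometric copy of
$\HH^2$ goes back to Hilbert. The main known facts are the following.
\begin{enumerate}
\item There is no $C^2$ isometric immersion of $\HH^2$ in $\R^3$ (Hilbert \cite{hilbert}, Efimov
\cite{efimov}; see also \cite{alexandrov}). There are $C^1$ ones \cite{nash,kuiper}.
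\item There is a $C^\infty$ isometric embedding in $\R^6$ (Blanu\v{s}a \cite{blanusa}), and a
$C^\infty$ isometric immersion in $\R^5$ (Rozendorn \cite{rozendorn}).
\item Every \emph{compact} Riemannian disk has a smooth isometric immersion in $\R^4$ (Poznyak
\cite{poznyak}; see also \cite{gromov-pdr,han-hong}).
\item There is an isometric immersion of $\HH^2$ in $\R^4$ which is piecewise analytic, but
globally only Lipschitz (Sabitov \cite{sabitov}).
\end{enumerate}
To our knowledge it has remained open whether the whole plane has a $C^2$ isometric immersion in
$\R^4$, even with self-intersections. We refer to \cite{borisenko,gromov-nash,han-hong} for the
history. Our main result settles this problem.

\begin{theorem}\label{tm:main}
There is a real-analytic isometric embedding of $\HH^2$ in $\R^4$. It can be chosen with image in
any given ball.
\end{theorem}

The least dimension is therefore $4$, for immersions and for embeddings, in every regularity
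class from $C^2$ to $C^\omega$. The proof is in Section \ref{sc:proof}. We now describe its three
ingredients.

\subsection{Rotations with a variable angle}

Bonsante, Mondello and Schlenker \cite{BMS} consider two hyperbolic metrics $h$ and
$h^\star=h(b\cdot,b\cdot)$, where $b$ is a self-adjoint Codazzi operator of determinant $1$. With
$E$ the identity and $J$ the complex structure of $h$, they set
$$ \beta_\theta=\cos(\theta/2)E+\sin(\theta/2)Jb~,\qquad h_\theta=h(\beta_\theta\cdot,\beta_\theta\cdot)~. $$
Their \emph{landslide} replaces $(h,h^\star)$ by $(h_\theta,h_{\theta+\pi})$. Two of its features
have analogs here, see \cite[Section 3]{BMS}.
\begin{itemize}
\item The sum $h_\theta+h_{\theta+\pi}$ does not depend on $\theta$.
\item The vector-valued $1$-form $\beta_\theta$ is closed, and this determines the curvature of
$h_\theta$.
\end{itemize}
So the single metric $h+h^\star$ is realized in a whole circle of products of two surfaces of
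constant curvature.

The first feature is pointwise algebra, and it also holds for the rotation defined below, whose
angle is a function. We use this
freedom to make the rotated forms closed for the \emph{trivial} connection, so that the product
becomes $\R^2\times\R^2$.

\begin{defi}\label{df:rotation}
Let $\alpha=(\alpha_1,\alpha_2)$ and $\alpha^\star=(\alpha_1^\star,\alpha_2^\star)$ be
$\R^2$-valued $1$-forms on a surface, and let $h=|\alpha|^2$ and $h^\star=|\alpha^\star|^2$. Given
a pair of functions $\theta=(\theta_1,\theta_2)$, we define the $\R^2$-valued $1$-form
$\beta_\theta$ by
$$ (\beta_\theta)_k=\cos(\theta_k/2)\,\alpha_k+\sin(\theta_k/2)\,\alpha_k^\star~,\qquad k=1,2~. $$
We call $h+h^\star=|\beta_\theta|^2+|\beta_{\theta+\pi}|^2$ the \emph{center} of the pair. (In
\cite{BMS} this word denotes its conformal class.)
\end{defi}

If $\beta_\theta$ and $\beta_{\theta+\pi}$ are exact, their primitives form a map to $\R^4$ which
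induces the center. This happens for $\alpha_k=\rho_k\,d\phi_k$, $\alpha_k^\star=d\rho_k$ and
$\theta_k=2\phi_k$. The map is then $(\rho_1e^{i\phi_1},\rho_2e^{i\phi_2})$. Suppose now that
\begin{equation}\label{eq:amplitudes}
g=\rho_1^2\,d\phi_1^2+\rho_2^2\,d\phi_2^2~,
\end{equation}
with amplitudes $\rho_k$ which are uniformly small together with three derivatives. Then the center
is close to $g$, and its curvature can be restored to $-1$ by multiplying both amplitudes by the
same function.

\subsection{Orthogonal coordinates with small amplitudes}

Isothermal coordinates cannot give bounded amplitudes in \eqref{eq:amplitudes}, because
$d\phi_1^2+d\phi_2^2$ would then be a complete flat metric conformal to $g$. We construct instead
global orthogonal coordinates $(x,y)$ adapted to two perpendicular geodesics. Outside a compact
set, each line $x=\mathrm{const}$ is an equidistant curve of the first geodesic, and each line
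$y=\mathrm{const}$ is an equidistant curve of the second.

If $g=A^2dx^2+B^2dy^2$, it follows that $A$ is bounded on each band $|x|\le n$, and $B$ on each
band $|y|\le n$. Reparameterizing $x$ and $y$ separately then makes both amplitudes as small as we
wish. The precise statement is Proposition \ref{pr:net}.

\subsection{Removing the double points}

The first two ingredients already give an immersion. Its first component spirals into the origin
both as $x\to+\infty$ and as $x\to-\infty$, and these two spirals meet. To separate them we let the
pole of the spiral move while $x$ crosses a thin band, and we do the same for $y$. Injectivity then
follows from a contraction estimate.

\subsection{Two extensions}

The embedding of Theorem \ref{tm:main} is bounded, hence not proper. One more coordinate makes it
proper.

\begin{theorem}\label{tm:proper}
There is a proper real-analytic isometric embedding of $\HH^2$ in $\R^5$.
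\end{theorem}

Hyperbolic $n$-space is known to have a $C^\infty$ isometric immersion in $\R^{4n-3}$ \cite{henke},
and a $C^\infty$ isometric embedding in $\R^{6n-6}$ \cite{henke-nettekoven}. Theorem \ref{tm:main}
lowers both dimensions.

\begin{cor}\label{cr:Hn}
For all $n\ge2$ there is a real-analytic isometric embedding of $\HH^n$ in $\R^{4n-4}$.
\end{cor}

Both statements are proved in Section \ref{sc:extensions}.

\subsection{Relations to earlier constructions}

The rotation described above formally resembles the landslide of \cite{BMS}. The maps
$\rho e^{i\phi}$ to which this rotation leads are classical: they are the twists of Nash \cite{nash}, and they
underlie \cite{blanusa,rozendorn,poznyak}. The idea of absorbing the error in a conformal factor,
through an elliptic equation, comes from the proof of Poznyak's theorem, see \cite{han-hong}. That
proof uses equal amplitudes, which is what restricts it to compact pieces of $\HH^2$. The new
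elements are the coordinates, the moving poles, and the estimates that make them compatible.

\subsection{Content of the paper}

Section \ref{sc:background} fixes the notation and lists the analytic tools. In Section
\ref{sc:rotation} we integrate the rotated forms and compute the curvature of the center. The
coordinates are built in Section \ref{sc:net}, and the spiral with two poles in Section
\ref{sc:spiral}. Section \ref{sc:proof} proves Theorem \ref{tm:main}. Section \ref{sc:extensions}
contains the two extensions and some questions.

\section{Background material}\label{sc:background}

\subsection{Notations}

We use the spatial coordinates $(X,Y)$ of the hyperboloid model, in which
\begin{equation}\label{eq:g}
g=dX^2+dY^2-\frac{(X\,dX+Y\,dY)^2}{1+X^2+Y^2}~.
\end{equation}
The \emph{axes} are the geodesics $\{X=0\}$ and $\{Y=0\}$. A function on $\HH^2$ is \emph{even} if
it is invariant under the reflections in both axes. The substitution $X=\sinh p$,
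$Y=\cosh p\,\sinh q$ gives $g=dp^2+\cosh^2\!p\;dq^2$, and $p$ is then the signed distance to
$\{X=0\}$. The function $X_0=\sqrt{1+X^2+Y^2}$ is proper, and satisfies $|dX_0|\le X_0$ and
$\nabla^2X_0=X_0\,g$.

Norms and covariant derivatives are those of $g$. We write $\|u\|_k=\sum_{j\le k}\sup|\nabla^ju|$.
The norm $\|u\|_{k,1/2}$ is obtained by adding the H\"older seminorm of exponent $1/2$ of
$\nabla^ku$, taken over pairs of points at distance at most $1$.

The construction depends on a small parameter $\eta>0$. Constants do not depend on $\eta$, and
$o(1)$ refers to the limit $\eta\to0$.

\subsection{A linear equation}

\begin{lemma}\label{lm:linear}
Let $\|N\|_{0,1/2}<\infty$. The equation $\Delta u-2u=N$ has a unique bounded solution on $\HH^2$,
and $\|u\|_{2,1/2}\le C\|N\|_{0,1/2}$. If $v$ is a bounded $C^2$ function with
$2v-\Delta v\ge|N|$, then $|u|\le v$.
\end{lemma}

\begin{proof}
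For $\delta>0$, the function $\psi=\pm u-v-\delta X_0$ tends to $-\infty$ at infinity and satisfies
$\Delta\psi\ge2\psi$. It has no positive maximum, so $\psi\le0$. Letting $\delta\to0$ gives the
last statement, and uniqueness. The solutions of the Dirichlet problems with zero boundary values
on large disks are bounded by $\frac12\sup|N|$. The interior Schauder estimates on unit disks
\cite[Chapter 6]{GT} give a convergent subsequence and the bound.
\end{proof}

\subsection{Three classical theorems}\label{ssc:classical}

We will use the following results.
\begin{itemize}
\item \emph{Schauder--Tychonoff theorem.} A continuous self-map of a non-empty compact convex
subset of a Fr\'echet space has a fixed point.
\item \emph{Elliptic regularity.} Let $u$ be a $C^2$ solution of an equation
$\mathcal F(\cdot,u,du,\nabla^2u)=0$ whose linearization at $u$ is elliptic. If $\mathcal F$ is
smooth, so is $u$ \cite[Lemma 17.16]{GT}. If $\mathcal F$ is analytic, so is $u$ \cite{morrey}.
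\item \emph{Whitney approximation} \cite{whitney}. Let $\psi$ be a smooth function on $\R^m$, and
let $\delta$ be a positive continuous function. There is an analytic function whose partial
derivatives of order at most $3$ differ from those of $\psi$ by less than $\delta$ at each point.
\end{itemize}

\section{Rotating a pair of metrics}\label{sc:rotation}

In this section we describe the pairs whose center we can realize in $\R^4$, and we write the
equation which expresses that the center is hyperbolic.

\subsection{Integrating the rotated forms}

Let $\epsilon>0$ and $s$ be smooth functions on $\R$. We set
\begin{equation}\label{eq:Z}
\phi(t)=\int_0^t\frac1\epsilon~,\qquad \Gamma(t)=-\int_0^ts'e^{i\phi}~,\qquad
Z(t,w)=\Gamma(t)+\epsilon(t)e^{w+i\phi(t)}~.
\end{equation}
We call $\Gamma$ the \emph{pole}. It moves only where $s'\neq0$.

\begin{prop}\label{pr:rotation}
Let $w_1,w_2$ be smooth functions of $(x,y)\in\R^2$, and let
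$$ F_1=\epsilon(x)e^{w_1}-s(x)~,\qquad F_2=\epsilon(y)e^{w_2}-s(y)~. $$
The map $f=(Z(x,w_1),Z(y,w_2)):\R^2\to\C^2$ is an immersion. Its induced metric is $h+h^\star$,
where
$$ h=e^{2w_1}dx^2+e^{2w_2}dy^2~,\qquad h^\star=dF_1^2+dF_2^2~. $$
\end{prop}

\begin{proof}
In Definition \ref{df:rotation} take $\alpha=(e^{w_1}dx,e^{w_2}dy)$, $\alpha^\star=(dF_1,dF_2)$ and
$\theta=(2\phi(x),2\phi(y))$. Since $\epsilon\phi'=1$, the components of $f$ satisfy
$$ df_k=e^{i\theta_k/2}(\alpha_k^\star+i\alpha_k)=(\beta_{\theta+\pi})_k+i(\beta_\theta)_k~. $$
So $f$ induces the center, which is positive definite because $h$ is.
\end{proof}

\subsection{The curvature of the center}

The center involves first derivatives of $w_1$ and $w_2$, so one might expect third derivatives in
its curvature. They do not appear, because $\alpha^\star$ is closed.

\begin{lemma}\label{lm:curvature}
Let $g_0$ be a smooth metric on a surface, with connection $\nabla^0$, Laplacian $\Delta_0$ and
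curvature $K_0$. Let $u$ be a smooth function and $F$ a smooth map to $\R^m$. The metric
$e^{2u}g_0+|dF|^2$ has curvature $-1$ if and only if
$$ \Delta_0u=K_0+e^{2u}+Q_{g_0}(u,F)~. $$
Here $Q_{g_0}(u,F)$ is a quadratic form in $(dF,\nabla^0dF)$ whose coefficients, in a
$g_0$-orthonormal frame, are universal analytic functions of $(u,du,dF)$.
\end{lemma}

\begin{proof}
Let $h=e^{2u}g_0$. The metric $G=h+|dF|^2$ is induced on the graph of $F$ in the product of $h$
with $\R^m$. The second fundamental form of the graph is the normal component of $(0,\nabla^hdF)$.
Let $\Pi$ be the inverse of the matrix $(\delta_{kl}+h(dF_k,dF_l))$, and let $D=\det\Pi^{-1}$. The
normal components of $(0,v)$ and $(0,v')$ have scalar product $\langle\Pi v,v'\rangle$, and $D$ is
the determinant of $G$ relative to $h$. If $F_{;ij}$ are the components of $\nabla^hdF$ in an
$h$-orthonormal frame, the Gauss equation reads
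$$ K_G\,D=K_h+R~,\qquad R=\langle\Pi F_{;11},F_{;22}\rangle-\langle\Pi F_{;12},F_{;12}\rangle~. $$
As $K_h=e^{-2u}(K_0-\Delta_0u)$, the equation holds with $Q_{g_0}=e^{2u}(D-1+R)$. This has the
stated form, because $D-1=|dF|_h^2+\sum_{k<l}|dF_k\wedge dF_l|_h^2$, and
$\nabla^hdF-\nabla^0dF$ is bilinear in $(du,dF)$.
\end{proof}

\section{Orthogonal coordinates on the hyperbolic plane}\label{sc:net}

\subsection{Main statement}

This section is devoted to the following proposition. Its third point, and with it the dependence
on $\eta$, serve only to let the poles move.

\begin{prop}\label{pr:net}
For each $\eta\in(0,1/4]$ there is a diffeomorphism $(x,y):\HH^2\to\R^2$, with
$g=A^2dx^2+B^2dy^2$ and $A,B>0$, which has the following properties.
\begin{enumerate}
\item The reflections in the axes are $(x,y)\mapsto(-x,y)$ and $(x,y)\mapsto(x,-y)$.
\item For each integer $n\geq1$ there is a constant $M_n$ such that, on $\{|x|\le n\}$,
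$$ A+|\nabla x|+|\nabla^2x|+|\nabla^3x|+\eta\,|\nabla^4x|\le M_n~. $$
\item For each $L>0$ there is a constant $C$ such that, for $\eta$ small enough, on
$\{|x|\le L\eta\}$,
$$ |\nabla^j(A-1)|\le C\eta^{2-j}~,\qquad 0\le j\le3~. $$
\end{enumerate}
Points (2) and (3) also hold with $(y,B)$ in place of $(x,A)$.
\end{prop}

Since $A=|\nabla x|^{-1}$, point (2) also bounds $A^{-1}$, $\nabla A$, $\nabla^2A$ and
$\eta\nabla^3A$ on $\{|x|\le n\}$.

\subsection{Preliminary coordinates}

Let $\chi:[0,\infty]\to[0,1]$ be smooth and non-decreasing, equal to $0$ on $[0,2]$ and to $1$ on
$[3,\infty]$. We set
\begin{equation}\label{eq:pq}
X=\sinh p\;(\cosh q)^{\chi\left(p^2/(q^2+\eta^2)\right)}~,\qquad
Y=\sinh q\;(\cosh p)^{\chi\left(q^2/(p^2+\eta^2)\right)}~.
\end{equation}
The exponents are smooth and homogeneous of degree $0$ in $(p,q,\eta)\neq0$. To obtain uniform
estimates we allow $\eta=0$, away from $p=q=0$.

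Near the set $\{|q|\ge|p|\}$ we have $X=\sinh p$ and $\partial_qY>0$. Moreover $Y=\sinh q$ when
$|q|=|p|$, and $Y\to\pm\infty$ as $q\to\pm\infty$. So this set is mapped bijectively onto
$\{|Y|\ge|X|\}$, with non-zero Jacobian. The same argument applies to $\{|p|\ge|q|\}$. For
$\eta>0$, therefore, $(p,q)$ are global coordinates on $\HH^2$, and the reflections change the
sign of $p$ or of $q$. By construction,
\begin{align*}
g&=dp^2+\cosh^2\!p\;dq^2 &&\text{on } V=\{q^2>3(p^2+\eta^2)\}~,\\
g&=\cosh^2\!q\;dp^2+dq^2 &&\text{on } H=\{p^2>3(q^2+\eta^2)\}~.
\end{align*}
On $V$, the function $p$ is the signed distance to $\{X=0\}$. On $H$, the function $q$ is the signed
distance to $\{Y=0\}$.

\subsection{Making the coordinates orthogonal}

We modify $q$ so that its level curves cross the lines $p=n$ at right angles. For each integer
$n\neq0$ let
$$ m_n(q)=-\frac{g(dp,dq)}{g(dp,dp)}(n,q)~. $$
This function is odd, $m_{-n}=-m_n$, and $m_n(q)=0$ unless $|n|/2<|q|<2|n|$. Choose an odd smooth
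function $\sigma_n=\sigma_{-n}$, supported in $(-1/2,1/2)$, with $\sigma_n'(0)=1$. We take
$\sup|\sigma_n|$ so small that $\sup|\sigma_n|\cdot\sup(|m_n|+|m_n'|)\le1/2$ for all
$\eta\in[0,1/4]$. Define
$$ y=q+\sum_{n\neq0}\sigma_n(p-n)\,m_n(q)~. $$
Then $\partial_qy\ge1/2$ and $|y-q|\le1/2$. The function $y$ is even in $p$ and odd in $q$, and
$y=q$ if $|p|\le1/2$ or $|q|\le1/2$. On the line $p=n$ we have $dy=dq+m_n\,dp$, so that
$g(dy,dp)=0$.

The vector field $W=\nabla y/|\nabla y|^2$ is thus tangent to these lines, and its flow preserves
each strip $\{|p|\le n\}$. Along this flow $y$ increases at unit speed, and $y$ is proper on the
strip. So, for $\eta>0$, the flow is complete and every orbit meets every level of $y$ exactly once.

On $\{|p|\le n,\ |q|\ge2n\}$ we have $y=q$ and $W=\partial_q$. Hence $p$ is eventually constant on
each forward orbit, and we define $x$ on the orbit to be this constant. The map $(x,y)$ is a
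diffeomorphism from $\{|p|\le n\}$ onto $[-n,n]\times\R$: its inverse is obtained by following the
flow from $(p,q)=(x,2n)$ for time $y-2n$. Since $dx(W)=0$, the coordinates $(x,y)$ are orthogonal.

\subsection{Proof of Proposition \ref{pr:net}}

The function $x$ is odd in $p$. The reflection $q\mapsto-q$ permutes the orbits and fixes a point
of each, so it preserves each of them, and $x$ is even in $q$. This proves (1). We check (2) in
three regions.

\emph{Far from the origin.} If $|x|\le n$ and $|q|>2n$, then $x=p$ is the signed distance to an
axis. If $|y|\le n$ and $|p|>2n+3$, the point lies in $H$ and $y=q$ is the signed distance to the
other axis. In both cases the bounds follow from invariance under translations along the axis. The
rest of the two bands lies in a compact set of the $(p,q)$-plane which does not depend on $\eta$.

\emph{At intermediate distance.} Let $\varrho=(p^2+q^2+\eta^2)^{1/2}$. The coefficients of $g$ and
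the function $y$ are smooth in $(p,q,\eta)$ where $\varrho>0$, and $dy\neq0$. The same holds for
$x$. Indeed, by symmetry we may assume that $q\ge0$. Then $y$ is positive at all later times along
the orbit, which therefore avoids $\varrho=0$ even if $\eta=0$. So $x$ is given by a smooth flow
up to a transversal. By compactness, the bounds hold uniformly where $\varrho\ge r_0$, for any
fixed $r_0>0$.

\emph{Near the origin.} Here $y=q$. We say that a function is $O_*(\varrho^k)$ if, for every $j$,
its derivatives of order $j$ in $(p,q)$ are $O(\varrho^{k-j})$. By \eqref{eq:pq}, $X-p$ and $Y-q$
are $O_*(\varrho^3)$. By \eqref{eq:g},
$$ g=dp^2+dq^2+O_*(\varrho^2)~. $$
The orbits of $W$ are therefore the solutions of an equation $dp/dq=O_*(\varrho^2)$.

Consider a point $(p_0,q_0)$ with $q_0\ge0$, at which $\varrho=r$ is small. On the
$r/10$-neighborhood of the segment from $(p_0,q_0)$ to $(p_0,3r)$ we have $r/2\le\varrho\le5r$.
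The $r/10$-neighborhood of the endpoint $(p_0,3r)$ lies in $V\cap\{|p|<1/2\}$, where the forward
orbits are vertical half-lines. So, near $(p_0,q_0)$, the function $x$ is the value at $q=3r$ of
the solution through the given point. After a dilation by $1/r$, we are integrating, over an
interval of bounded length, an equation whose right-hand side is $O(r^2)$ in every $C^j$ norm. Its
flow differs from the identity by $O(r^2)$ in every $C^j$ norm. Scaling back gives
\begin{equation}\label{eq:origin}
x-p=O_*(\varrho^3)~,\qquad A-1=O_*(\varrho^2)~,\qquad B-1=O_*(\varrho^2)~.
\end{equation}
The Christoffel symbols are $O_*(\varrho)$. So $\nabla^jx$ and $\nabla^jy$ are $O(\varrho^{3-j})$
for $j\ge2$. As $\varrho\ge\eta$, point (2) follows.

We turn to (3). The half-lines $\{p=t,\ |q|\ge2(L+1)\eta\}$ with $|t|\le L\eta$ lie in
$V\cap\{|p|<1/2\}$. Near them $x=p$ and $A=1$. On the rest of the band $\{|x|\le L\eta\}$ we have
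$|y|\le2(L+1)\eta$. By (2), such points are at distance $O(\eta)$ from the origin. Since
$|p|\le|X|$ and $|q|\le|Y|$, they satisfy $\eta\le\varrho\le C\eta$, and \eqref{eq:origin} gives
the estimate.

On the band $\{|y|\le L\eta\}$ we have $y=q$. There $B=1$ for $|p|\ge2(L+1)\eta$, and
\eqref{eq:origin} applies to the remaining points. \qed

\subsection{Choice of the amplitudes}

\begin{lemma}\label{lm:lambda}
There is an even smooth function $\lambda:\R\to\R$, independent of $\eta$, with $\lambda(0)=0$ and
$\lambda'(t)\ge t$ for $t\ge0$, such that the following holds.
\begin{enumerate}
\item The functions $a_1=e^{-\lambda(x)}A$ and $a_2=e^{-\lambda(y)}B$ satisfy $\|a_k\|_2\le C$ and
$\|a_k\|_3\le C/\eta$.
\item If $u$ is even and $\|u\|_2\le1$, then $w_1=u+\log A$ and $w_2=u+\log B$ satisfy
$$ |\partial_xw_k|\le\tfrac1{20}|\lambda'(x)|~,\qquad |\partial_yw_k|\le\tfrac1{20}|\lambda'(y)|~,
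\qquad k=1,2~. $$
\end{enumerate}
\end{lemma}

\begin{proof}
We have
$$ \partial_xw_1=A^2g(dx,\,du+d\log A)~,\qquad \partial_x(w_2-w_1)=A^2\Delta x~. $$
By Proposition \ref{pr:net}, these functions vanish at $x=0$ and have bounded gradient on
$\{|x|\le n\}$, where $|\partial_x|=A$ is also bounded. So $|\partial_xw_k|\le M_n'|x|$ on this
band, with $M_n'$ independent of $u$ and $\eta$. In the same way $|\partial_yw_k|\le M_n'|y|$ on
$\{|y|\le n\}$.

Let $\mu:[0,\infty)\to[1,\infty)$ be continuous and increasing, and let
$\kappa(v)=\exp(-\int_0^v\mu)$. Choose a smooth function $\zeta\ge0$, with compact support in
$(0,1)$, such that $\int\kappa\zeta=1$. Set
$$ \bar\kappa(v)=\int\kappa(v+v')\zeta(v')\,dv'~,\qquad e^{-\lambda(t)}=\bar\kappa(t^2)~. $$
Then $-\bar\kappa'\ge\mu\bar\kappa$, so that $\lambda'(t)\ge2t\mu(t^2)$ for $t\ge0$. Moving the
derivatives onto $\zeta$ shows that those of $e^{-\lambda}$, up to order $3$, are
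$O\big((1+|t|)^3\kappa(t^2)\big)$. We can choose $\mu$ larger than any given locally bounded
function, and make $\kappa$ decay as fast as we wish. The first choice gives (2). The second gives
(1), in view of Proposition \ref{pr:net}(2).
\end{proof}

\section{A spiral with two poles}\label{sc:spiral}

In this section we choose the functions $\epsilon$ and $s$ in \eqref{eq:Z}, and we study the
resulting map $Z$.

\subsection{The model curve}

Fix an even smooth function $\nu\ge0$ with support $[-\pi/2,\pi/2]$, such that $\nu'<0$ on
$(0,\pi/2)$ and $\int_0^{\pi/2}\nu(v)\cos v\,dv=2$. Let $\varphi$ be the inverse of
$v\mapsto\int_0^v(1+\nu)$, and set
$$ P=\nu\circ\varphi~,\qquad L=\varphi^{-1}(\pi/2)~. $$
Thus $P$ is even, it has support $[-L,L]$, and $\varphi'=1/(1+P)$. We define
$$ c(\xi)=-\int_0^\xi P'e^{i\varphi}~,\qquad Z_0(\xi,w)=c(\xi)+(1+P(\xi))e^{w+i\varphi(\xi)}~,
\qquad \gamma(\xi)=Z_0(\xi,0)~, $$
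and $c_\pm=c(\pm L)$. Then $\gamma'=ie^{i\varphi}$ and $\gamma(-\xi)=\overline{\gamma(\xi)}$. For
$\pm\xi\ge L$, the curve $\gamma$ runs along the unit circle centered at $c_\pm$.

\begin{lemma}\label{lm:model}
We have $\im c_\pm=\pm2$, and $|\gamma(\xi)-c_+|>1$ for $-L\le\xi<L$. There is $w_0>0$ such that
$Z_0$ embeds $[-L-1,L+1]\times[-w_0,w_0]$.
\end{lemma}

\begin{proof}
Integration by parts gives $\im c_+=-\int_0^{\pi/2}\nu'(v)\sin v\,dv=2$. The function $\im\gamma$
is odd, and it is strictly increasing on $[-L,L]$. So $|\gamma-c_+|\ge2$ on $[-L,0]$. For
$0\le\xi<L$ we have $|c(\xi)-c_+|<\int_\xi^L|P'|=P(\xi)$, whence $|\gamma(\xi)-c_+|>1$. (This is
the Tait--Kneser nesting of osculating circles.)

It follows that $\gamma$ is injective on $[-L-1,L+1]$. Since $dZ_0$ is invertible along $w=0$, the
last statement follows.
\end{proof}

\subsection{Self-intersections of the spiral}

From now on we use \eqref{eq:Z} with
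\begin{equation}\label{eq:choice}
\epsilon(t)=\eta e^{-\lambda(t)}+\eta P(t/\eta)~,\qquad s(t)=\eta P(t/\eta)+\tau(t)~.
\end{equation}
Here $\tau$ is any even smooth function such that
\begin{equation}\label{eq:tau}
|\tau'|\le\eta^3|\lambda'|e^{-2\lambda}~.
\end{equation}
It is needed only for analyticity, and the estimates below are uniform in $\tau$. Note that
$Z(-t,w)=\overline{Z(t,w)}$. For $0\le t\le t'$, integrating $|s'|$ gives
\begin{equation}\label{eq:pole}
|\Gamma(t)-\Gamma(t')|\le\eta P(t/\eta)+\eta^3e^{-2\lambda(t)}\min\big(1,\lambda(t')-\lambda(t)\big)~.
\end{equation}
In particular $\Gamma$ has limits $\Gamma_\pm$ at $\pm\infty$.

\begin{lemma}\label{lm:spiral}
Fix $C_1>0$, and let $\Omega=\{(t,w):|w|\le C_1\eta^2+\lambda(t)/10\}$. For $\eta$ small enough, the
following holds.
\begin{enumerate}
\item On $\Omega$ we have $|Z|\le C\eta$ and $Z\neq\Gamma_\pm$. Moreover $Z\to\Gamma_\pm$ as
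$t\to\pm\infty$, uniformly in $w$.
\item If two points $(t,w)$ and $(t',w')$ of $\Omega$ have the same image under $Z$, then
$tt'\ge0$ and $|\lambda(t)-\lambda(t')|\le2|w-w'|$.
\end{enumerate}
\end{lemma}

\begin{proof}
The maps $(\xi,w)\mapsto Z(\eta\xi,w)/\eta$ converge to $Z_0$ in $C^1$ on compact sets, and
$\Gamma_\pm/\eta\to c_\pm$. Since $\lambda(t)=O(t^2)$ near $0$, on $\Omega$ we have
\begin{equation}\label{eq:central}
w=O(\eta^2)\quad\text{and}\quad Z(t,w)/\eta=\gamma(t/\eta)+o(1)\qquad\text{if }|t|\le(L+1)\eta~.
\end{equation}
On all of $\Omega$ we have $\frac12e^{-2\lambda}\le e^{w-\lambda}\le(1+o(1))e^{-9\lambda/10}$. For
$t\ge L\eta$ we have $|Z-\Gamma(t)|=\eta e^{w-\lambda(t)}$. So \eqref{eq:pole} and the symmetry give
\begin{equation}\label{eq:tail}
0<|Z(t,w)-\Gamma_\pm|\le(1+o(1))\,\eta\,e^{-9\lambda(t)/10}\qquad\text{if }\pm t\ge L\eta~.
\end{equation}
Point (1) follows from \eqref{eq:central}, \eqref{eq:tail} and Lemma \ref{lm:model}.

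For (2) we may assume, by symmetry, that $|t|\le t'$. If $t'\le(L+1)\eta$, then $(t,w)=(t',w')$ by
Lemma \ref{lm:model}, since embeddings of a compact rectangle form a $C^1$-open set.

Suppose that $t'>(L+1)\eta$. By \eqref{eq:tail}, the common value satisfies
$|Z/\eta-c_+|\le1+o(1)$. As $|c_+-c_-|=4$, this excludes $t\le-L\eta$. By \eqref{eq:central} and
Lemma \ref{lm:model}, it then forces $t/\eta\ge L-o(1)$. In particular $t>0$ and $P(t/\eta)=o(1)$.

Let $\delta=\lambda(t')-\lambda(t)\ge0$. The equality of the two values of $Z$ implies
$\epsilon(t)e^w-\epsilon(t')e^{w'}\le|\Gamma(t)-\Gamma(t')|$. With \eqref{eq:pole} this gives
$$ e^{w'-\lambda(t')}\ge e^{w-\lambda(t)}+P(t/\eta)(e^w-1)-\eta^2e^{-2\lambda(t)}\min(1,\delta)~. $$
The middle term vanishes if $t\ge L\eta$. If $t<L\eta$ it is $o(\eta^2)$, while
$e^{w-\lambda(t)}=1+o(1)$ and $\delta\ge\int_{L\eta}^{(L+1)\eta}v\,dv\ge\eta^2/2$. Dividing by
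$e^{w-\lambda(t)}$, we obtain in both cases
$$ e^{w'-w-\delta}\ge1-o(1)\min(1,\delta)\ge e^{-\delta/2}~. $$
Hence $\delta\le2(w'-w)$.
\end{proof}

\section{Proof of Theorem \ref{tm:main}}\label{sc:proof}

We apply Proposition \ref{pr:rotation} in the coordinates of Proposition \ref{pr:net}, with
$\epsilon$ and $s$ given by \eqref{eq:choice}, and with
$$ w_1=u+\log A~,\qquad w_2=u+\log B~. $$
The function $u$ is the unknown. Until Section \ref{ssc:analytic} we take $\tau=0$. The map $f$
then induces the metric $G=e^{2u}g+|dF|^2$, where
\begin{equation}\label{eq:F}
F_1=\eta a_1e^u+\eta P(x/\eta)(Ae^u-1)~,\qquad F_2=\eta a_2e^u+\eta P(y/\eta)(Be^u-1)~.
\end{equation}

\subsection{Making the center hyperbolic}

\begin{prop}\label{pr:solve}
There is a constant $C_0$ such that, for $\eta$ small enough, the set
$$ \cB=\big\{u\text{ even}:\ \|u\|_{2,1/2}\le1,\ \sup|u|\le C_0\eta^2\big\} $$
contains a smooth function for which $G$ has curvature $-1$.
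\end{prop}

\begin{proof}
By Lemma \ref{lm:curvature}, we have to solve
\begin{equation}\label{eq:main}
\Delta u-2u=N(u)~,\qquad N(u)=e^{2u}-1-2u+Q_g(u,F)~.
\end{equation}
Below, $C$ denotes constants independent of $C_0$, while $C'$ may depend on $C_0$. We take $\eta$
small in terms of $C_0$. Let $u\in\cB$.

\emph{Estimates on $F$.} By Lemma \ref{lm:lambda}(1) and interpolation,
$$ \|\eta a_ke^u\|_2\le C\eta~,\qquad\|\eta a_ke^u\|_{2,1/2}\le C\eta^{1/2}~. $$
The other terms of \eqref{eq:F} are supported in the cross
$\Lambda=\{|x|\le L\eta\}\cup\{|y|\le L\eta\}$. To estimate them we use the scaled norm
$$ [v]=\sum_{j\le2}\eta^j\sup|\nabla^jv|+\eta^{5/2}\,\|\nabla^2v\|_{0,1/2}~, $$
which satisfies $[vv']\le C[v][v']$. By Proposition \ref{pr:net}(2) and (3),
$$ [P(x/\eta)]\le C~,\qquad[P(x/\eta)(A-1)]\le C\eta^2~. $$
Taylor's formula on geodesic segments of length $\eta$ gives $|\nabla u|\le C'\eta$. Hence
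$[e^u-1]\le C'\eta^2$. Writing $Ae^u-1=(A-1)e^u+(e^u-1)$, we find
$[\eta P(x/\eta)(Ae^u-1)]\le C'\eta^3$. The same holds for the second term of $F_2$. Altogether,
\begin{equation}\label{eq:Fest}
\|dF\|_{1,1/2}\le C'\eta^{1/2}~,\qquad |dF|+|\nabla dF|\le C\eta+C'\eta\,\mathbf 1_\Lambda~.
\end{equation}
Since $Q_g$ is quadratic in $(dF,\nabla dF)$ with bounded coefficients, it follows that
\begin{equation}\label{eq:Nest}
\|N(u)\|_{0,1/2}\le C'\eta~,\qquad |N(u)|\le C_*\eta^2+C'\eta^3+C'\eta^2\,\mathbf 1_\Lambda~,
\end{equation}
where $C_*>0$ does not depend on $C_0$. We now fix $C_0=C_*$.

\emph{A fixed point.} Let $Tu$ be the bounded solution of $(\Delta-2)Tu=N(u)$. By Lemma
\ref{lm:linear} it is even, and $\|Tu\|_{2,1/2}\le C'\eta\le1$.

To bound $|Tu|$ we use a barrier. Let $d$ be the signed distance to an axis, let
$\ell=\sqrt{d^2+\eta^2}$, and let $v=e^{-\ell}$. With primes denoting derivatives in $d$,
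$$ 2v-\Delta v=(2-\ell'^2+\ell''+\ell'\tanh d)\,v\ge\ell''v=\eta^2\ell^{-3}e^{-\ell}~. $$
By Proposition \ref{pr:net}(2), each point of $\Lambda$ is within $C\eta$ of an axis. So the sum
$\bar v$ of the two functions $v$ satisfies $0<\bar v\le2$ and
$2\bar v-\Delta\bar v\ge(C\eta)^{-1}\mathbf 1_\Lambda$. Lemma \ref{lm:linear} and \eqref{eq:Nest}
now give
$$ |Tu|\le\tfrac12C_*\eta^2+C'\eta^3(1+\bar v)\le C_0\eta^2~. $$
Thus $T$ maps $\cB$ to itself.

The set $\cB$ is convex, and it is compact for the topology of $C^2$ convergence on compact sets.
If $u_j\to u$ in this topology, every limit point of $Tu_j$ is a bounded solution of the equation
defining $Tu$, so it equals $Tu$. Hence $T$ is continuous, and it has a fixed point $u$.

\emph{Regularity.} The Hessian of $u$ enters $N(u)$ only through the terms
$\epsilon(x)Ae^u\nabla^2u$ of $\nabla dF_1$ and $\epsilon(y)Be^u\nabla^2u$ of $\nabla dF_2$. Their
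coefficients are $O(\eta)$. By \eqref{eq:Fest}, the derivative of $N$ with respect to $\nabla^2u$
is $O(\eta^2)$. So \eqref{eq:main} is elliptic at $u$, and $u$ is smooth.
\end{proof}

For this function $u$, the metric $G\ge e^{2u}g$ is complete and has curvature $-1$ on a simply
connected surface. It is therefore isometric to $\HH^2$, and $f$ gives a smooth isometric immersion
of $\HH^2$ in $\R^4$.

\subsection{Injectivity}

\begin{prop}\label{pr:injective}
Fix $C_1>0$, let $\eta$ be small enough, and let $\tau$ be as in \eqref{eq:tau}. Let $w_1,w_2$ be
even smooth functions such that $|w_1(0,y)|\le C_1\eta^2$, $|w_2(x,0)|\le C_1\eta^2$, and
$$ |\partial_xw_k|\le\tfrac1{10}|\lambda'(x)|~,\qquad|\partial_yw_k|\le\tfrac1{10}|\lambda'(y)|~,
\qquad k=1,2~. $$
Then $f=(Z(x,w_1),Z(y,w_2))$ is an embedding, and $|f|\le C\eta$.
\end{prop}

\begin{proof}
Consider two points $(x,y)$ and $(x',y')$, and set
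$\delta=|\lambda(x)-\lambda(x')|+|\lambda(y)-\lambda(y')|$. As $w_k$ is even, we can integrate along
two coordinate segments in the first quadrant. This gives
$$ |w_k(x,y)-w_k(x',y')|\le\delta/10~. $$
In particular $(x,w_1)$ and $(y,w_2)$ always lie in the set $\Omega$ of Lemma \ref{lm:spiral}.

Suppose that $f(x,y)=f(x',y')$. Applying Lemma \ref{lm:spiral}(2) to both components, we get
$xx'\ge0$, $yy'\ge0$ and $\delta\le4\delta/10$. So $\delta=0$, and the two points coincide.

By Lemma \ref{lm:spiral}(1), $|f|\le C\eta$, and $f$ is a proper map to the open set
$(\C\setminus\{\Gamma_+,\Gamma_-\})^2$. Being also an injective immersion, it is an embedding.
\end{proof}

The hypotheses hold for the function $u$ of Proposition \ref{pr:solve}, by Lemma \ref{lm:lambda}(2)
and Proposition \ref{pr:net}(3). This proves Theorem \ref{tm:main} in class $C^\infty$.

\subsection{Analyticity}\label{ssc:analytic}

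Fix a small $\eta$. Since $\epsilon$ is even and bounded, $\phi$ is an odd diffeomorphism of $\R$.
We give the surface the analytic structure defined by the coordinates $(\phi(x),\phi(y))$.

By Whitney's theorem, followed by averaging over the reflections, we can find even functions
$\tilde A,\tilde B>0$ on the surface, and an even function $\tau$ on $\R$, such that:
\begin{itemize}
\item $\epsilon(x)\tilde A$ and $\epsilon(y)\tilde B$ are analytic, and
$s(t)=\eta P(t/\eta)+\tau(t)$ is an analytic function of $\phi(t)$;
\item $\tilde A-A$, $\tilde B-B$ and $\tau$, with their derivatives up to order $3$, are smaller
than any positive continuous functions prescribed in advance.
\end{itemize}
We repeat the construction with these data, keeping $\epsilon$ and $\phi$ unchanged. The induced
metric becomes $e^{2u}\tilde g+|d\tilde F|^2$, where
$$ \tilde g=\tilde A^2dx^2+\tilde B^2dy^2~,\qquad
\tilde F=\big(\epsilon(x)\tilde Ae^u-s(x),\ \epsilon(y)\tilde Be^u-s(y)\big)~. $$
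The metric $\tilde g$ is analytic, since $\tilde A\,dx=\epsilon(x)\tilde A\,d\phi(x)$ and likewise
for $\tilde B\,dy$. By Lemma \ref{lm:curvature}, the curvature equation is analytic. We write it
as $\Delta u-2u=\tilde N(u)$, with
$$ \tilde N(u)=(\Delta-\Delta_{\tilde g})u+K_{\tilde g}+e^{2u}-2u+Q_{\tilde g}(u,\tilde F)~. $$

We can make $\tilde g-g$, $\epsilon(x)(\tilde A-A)$, $\epsilon(y)(\tilde B-B)$, $\tau(x)$ and
$\tau(y)$ arbitrarily small in the norm $\|\cdot\|_3$. For the last two, this uses Proposition
\ref{pr:net}(2). We can therefore arrange that $\tilde g\ge g/2$ and that, for all $u\in\cB$, the
equation is elliptic at $u$ and $\|\tilde N(u)-N(u)\|_{0,1/2}\le\eta^3$. Then \eqref{eq:Nest}
still holds, and the fixed point argument gives a solution $u\in\cB$. By elliptic regularity $u$
is analytic, and so is $f$.

It remains to check injectivity. We ask that $\log(\tilde A/A)$ and $\log(\tilde B/B)$ be at most
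$\eta^2$ in absolute value, with second derivatives in $(x,y)$ bounded by $1/20$. These functions
are even and $|\lambda'(t)|\ge|t|$. So, by Lemma \ref{lm:lambda}(2), the functions $u+\log\tilde A$
and $u+\log\tilde B$ satisfy the hypotheses of Proposition \ref{pr:injective}. For the same reasons
\eqref{eq:tau} holds when $\tau'$ and $\tau''$ are small enough.

Hence $f$ is an analytic embedding which induces a complete metric of curvature $-1$. An isometry
between analytic metrics is analytic, so we obtain an analytic isometric embedding of $\HH^2$. Its
image lies in a ball of radius $C\eta$, and $\eta$ is arbitrarily small. This proves Theorem
\ref{tm:main}. \qed

\section{Extensions and questions}\label{sc:extensions}

\subsection{Proof of Theorem \ref{tm:proper}}

The function $F_3=\eta\log X_0$ is even and proper, and $\|dF_3\|_2\le C\eta$. The map
$(f,F_3)$ to $\R^5$ induces $e^{2u}g+|dF|^2$, where now $F=(F_1,F_2,F_3)$. The estimates
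\eqref{eq:Fest} still hold, so the proof of Proposition \ref{pr:solve} applies unchanged. In Section
\ref{ssc:analytic} we also replace $F_3$ by an even analytic function close to it in the norm
$\|\cdot\|_3$. The first four components still form an embedding, by Proposition
\ref{pr:injective}, and the fifth is proper. \qed

\subsection{Proof of Corollary \ref{cr:Hn}}

In horospherical coordinates, the metric of $\HH^n$ is
$$ dt^2+e^{2t}\sum_{j=1}^{n-1}dx_j^2=\sum_{j=1}^{n-1}\Big(\frac{dt^2}{n-1}+e^{2t}dx_j^2\Big)~. $$
So the map $(t,x_1,\dots,x_{n-1})\mapsto\big((t,x_j)\big)_j$ is an analytic isometric embedding of
$\HH^n$ in a product of $n-1$ complete planes of curvature $1-n$. After scaling, Theorem
\ref{tm:main} embeds each factor in $\R^4$. \qed

\subsection{Other questions}

Our estimates require small amplitudes, and the surface we construct accumulates on a union of four
planes.

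\begin{question}
Is there a proper $C^2$ isometric embedding of $\HH^2$ in $\R^4$?
\end{question}

Constant curvature enters the argument in an essential way: it lets us recognize the center from a
single scalar equation.

\begin{question}
Does every complete, simply connected surface of negative curvature have a smooth isometric
embedding in $\R^4$?
\end{question}

\end{document}
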